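\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}

\title{Hodge structures of compact K\"ahler manifolds come from projective varieties and complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

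\begin{abstract} We prove that, up to semisimplification and Tate twist, the rational Hodge structure on the cohomology of any compact K\"ahler manifold is a direct summand of that of the product of a smooth projective variety and a complex torus. When the Hodge structure is polarizable, the torus is not needed. We also prove that the local systems attached to a holomorphic map from a compact K\"ahler manifold to a projective variety are of geometric origin. The proofs use the recently obtained existence of good minimal models of K\"ahler manifolds, in the case of algebraic dimension zero.
\end{abstract}

\section{Introduction}
Kodaira \cite{kodaira} showed that every compact K\"ahler surface is a limit of projective surfaces, and Lin \cite{lin} extended this to threefolds. In each dimension $\geq 4$, Voisin \cite{voisin} found compact K\"ahler manifolds which do not have the homotopy type of a projective manifold. She later showed that the failure cannot always be repaired by changing the bimeromorphic model \cite{voisinjdg}, nor by allowing the projective fiber to be singular \cite{voisinspec}. In all these examples the obstruction is a non-polarizable rational Hodge structure manufactured from a complex torus.

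Behind the Kodaira problem lies a broader question, a form of which is raised in \cite{pps}: which part of the Hodge theory of compact K\"ahler manifolds is missing from algebraic geometry? We show that complex tori account for all the missing irreducible Hodge structures, and that no monodromy representation is missing.

\begin{Defi} The constituents of a rational mixed Hodge structure, or of a local system, are its irreducible subquotients. The semisimplification $H^{ss}$ of $H$ is the direct sum of the graded pieces of a Jordan--H\"older filtration of $H$.
\end{Defi}
Hodge structures are not assumed to be polarizable, so even pure ones need not be semisimple. Our main result is the following.

\begin{theo}\label{theomain} Let $X$ be a compact K\"ahler manifold and $k$ an integer. There exist a smooth projective variety $Y$, a complex torus $T$ and an integer $r$ such that the Hodge structure $H^k(X,\Q)^{ss}$ is a direct summand of $H^{k+2r}(Y\times T,\Q)(r)$.
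\end{theo}
Since $Y\times T$ is K\"ahler, this determines, in terms of projective varieties and tori, exactly which irreducible Hodge structures occur up to twist in K\"ahler geometry. The semisimplification cannot be omitted, even for surfaces (Section \ref{secremarks}). In the polarizable case the torus disappears.

\begin{theo}\label{theopol} Let $X$ be a compact K\"ahler manifold and $H$ a polarizable subquotient of the Hodge structure $H^k(X,\Q)$. Then $H$ is a direct summand of $H^{k+2r}(Y,\Q)(r)$ for some smooth projective variety $Y$ and some $r$.
\end{theo}

Both results rest on the following statement about monodromy.

\begin{theo}\label{theols} Let $f:X\to B$ be a surjective holomorphic map from a compact K\"ahler manifold to a smooth projective variety. There exist a dense Zariski open set $B^0\subset B$ and a smooth projective morphism $g:Y^0\to B^0$, with $Y^0$ possibly disconnected, such that each local system $R^kf_*\Q_{\mid B^0}$ is a direct summand of $\bigoplus_jR^jg_*\Q$.
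\end{theo}
Simpson \cite[Section 12]{simpson} conjectured that local systems underlying polarized integral variations of Hodge structure are of geometric origin. Theorem \ref{theols} proves this for those produced by compact K\"ahler manifolds.

Theorem \ref{theomain} imposes concrete restrictions. Recall that the Hodge group of a rational Hodge structure is the smallest $\Q$-group whose real points contain the circle acting by $z^{p-q}$ on $H^{p,q}$. Its Lie algebra is a Hodge structure of weight $0$. We say that a Hodge structure of weight $0$ has \emph{level at most two} if its only types are $(-1,1)$, $(0,0)$, $(1,-1)$.

\begin{coro}\label{coromt} Let $X$ be a compact K\"ahler manifold, $\g$ the Lie algebra of the Hodge group of $H^*(X,\Q)$, and $\uu\subset\g$ that of its unipotent radical.

(i) Each $\Q$-simple ideal of $\g/\uu$ is polarizable or has level at most two.

(ii) The ideal $\uu$ has level at most two and acts faithfully on $H^2(X,\Q)$.
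\end{coro}
Part (ii) is elementary, whereas (i) does not follow from the Hodge--Riemann relations (Section \ref{secremarks}).

Let us mention the closest earlier results. Theorem \ref{theopol} for complex tori is due to Charles \cite{charles}. Theorem \ref{theomain} for hyper-K\"ahler manifolds follows from work of Verbitsky \cite{verbitsky} and Looijenga--Lunts \cite{LL}, see \cite{ksv}. Tighe \cite{tighe} extended their theory to symplectic varieties with isolated singularities. On the positive side of the Kodaira problem, Hacon and Wang \cite{hwapprox} recently proved that minimal K\"ahler varieties have algebraic approximations, and Jiang and Li \cite{jiangli} that K\"ahler groups are projective. We do not use these two results. They say nothing about the Hodge structure of $X$ itself, and our theorems also apply to manifolds that have no algebraic approximation on any bimeromorphic model.

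We do use one recent result, Theorem \ref{theommp} below, on the existence of good minimal models. It comes from preprints of 2025 and 2026, and all three theorems above depend on it.

The proofs cut a K\"ahler manifold into successive fibrations, following Fujiki \cite{fujikistructure} and Campana \cite{campana26}. For Theorem \ref{theols}, the point is to find a class of constructible sheaves which is stable under direct images between non-algebraic spaces. The stability then has to be checked only when the fibers are curves, or are bimeromorphic to tori or to symplectic varieties. This is done in Section \ref{secls}, after the preparations of Section \ref{secprel}. In Section \ref{sechs}, Theorem \ref{theols} allows us to prove Theorem \ref{theomain} by induction on the dimension. Theorem \ref{theopol} and Corollary \ref{coromt} are deduced in Section \ref{secfurther}.

\section{Preliminary results\label{secprel}}
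\subsection{Conventions}
Cohomology has rational coefficients unless otherwise stated. Compact K\"ahler manifolds are connected, and $a(X)$ denotes the algebraic dimension.

A \emph{$\cC$-variety} is a Zariski open subset of a reduced compact complex space in Fujiki's class $\cC$. Subvarieties and constructible sheaves are defined by analytic subsets of the compactification. Morphisms are holomorphic maps which extend meromorphically. To \emph{shrink} means to pass to a dense Zariski open set. We use the following standard facts.
\begin{itemize}
\item Subvarieties, products, and finite \'etale covers of smooth $\cC$-varieties are $\cC$-varieties. An irreducible compact $\cC$-variety has a K\"ahler desingularization. Its Douady space has countably many irreducible components, which are compact and in $\cC$ \cite{fujikidouady}.
\item For a morphism $f$, the functors $R^if_!$ preserve constructibility, and $f$ becomes a topological fiber bundle after shrinking the base \cite{verdier}. A dominant morphism $Z\to W$ of irreducible $\cC$-varieties factors, after shrinking both, as
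\begin{equation}\label{eqstein} Z\to W'\to W,\qquad W'\to W\ \text{finite \'etale},\quad \pi_1(Z)\to\pi_1(W')\ \text{surjective}.\end{equation}
\item The groups $H^*$ and $H^*_c$ of $\cC$-varieties carry mixed Hodge structures, compatible with pull-backs, cup-products, excision and Poincar\'e duality. For a surjective morphism $X\to Y$ of compact K\"ahler manifolds and a smooth fiber $X_y$, the image of $H^k(X)\to H^k(X_y)$ is the space of monodromy invariants. See \cite{delignehodge}, \cite{fujikimhs}.
\end{itemize}

A \emph{cover} of a compact K\"ahler manifold is a generically finite surjective morphism from a compact K\"ahler manifold. A \emph{family} is a surjective morphism $f:X\to Y$ of compact K\"ahler manifolds with connected fibers, and $X_y$ always denotes a smooth fiber. A \emph{base change} replaces $Y$ by a compact K\"ahler manifold $Y'$ surjecting onto $Y$, \emph{possibly of larger dimension}. It replaces $X$ by a K\"ahler desingularization of the main component of $X\times_YY'$ which does not modify the smooth fibers.

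The following lemma is in the spirit of \cite{claudon}.
\begin{lemm}\label{lepol} Let $f:X\to Y$ be a surjective morphism of compact K\"ahler manifolds. Over the set of regular values, the local system $R^kf_*\Q$ underlies a rationally polarized variation of Hodge structure with the Hodge numbers of $H^k(X_y)$. In particular it is semisimple.
\end{lemm}
\begin{proof} A K\"ahler class on $X$ gives a flat real polarization $Q_0$. The space of flat $(-1)^k$-symmetric forms is defined over $\Q$, so it contains a rational form $Q_1$ close to $Q_0$. Write $Q_1=Q_0(u\,\cdot,\cdot)$, where $u$ is flat, self-adjoint for $Q_0$ and close to the identity. The power series $v=\sqrt u$ is flat, real and self-adjoint, so $Q_1=Q_0(v\,\cdot,v\,\cdot)$. Hence $v^{-1}F^\bullet$ is a variation of Hodge structure polarized by $Q_1$. Semisimplicity follows from \cite[Theorem 7.25]{schmid}.
\end{proof}

\subsection{Manifolds of algebraic dimension zero}
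\begin{theo}\label{theommp} A compact K\"ahler manifold which is not uniruled and has algebraic dimension zero is bimeromorphic to a compact K\"ahler space with canonical singularities and torsion canonical bundle.
\end{theo}
Indeed, the canonical class is pseudoeffective by Ou \cite{ou}. There is then a good minimal model by \cite[Corollary 1.2]{hwmmp} or \cite[Theorem 1.1]{huliu}, both of which rest on the abundance results of \cite{oai1}, \cite{oai2}. Finally a semiample line bundle is torsion if there is no nonconstant meromorphic function.

A \emph{primitive symplectic variety} is a normal compact K\"ahler space $S$ with rational singularities such that $H^1(S,\cO_S)=0$ and $H^0(S_{\rm reg},\Omega^2)$ is spanned by a symplectic form. This form extends to any resolution. We say that $X$ is \emph{fibered} if it has a meromorphic map of generic rank $r$ to a compact $\cC$-variety, with $0<r<\dim X$.

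\begin{lemm}\label{letri} Let $X$ be a compact K\"ahler manifold with $a(X)=0<\dim X$. Then $X$ has a cover $X_1$ with one of the following properties.

(a) Every cover of $X_1$ is fibered.

(b) Every cover of $X_1$ is bimeromorphic to a complex torus.

(c) $X_1$ is bimeromorphic to a primitive symplectic variety, and for every cover $X_2$ of $X_1$, the space $H^{2,0}(X_2)$ is spanned by a generically nondegenerate form.
\end{lemm}
\begin{proof} If $X$ is uniruled, it is fibered by its rational quotient, since rationally connected K\"ahler manifolds are projective. Otherwise apply Theorem \ref{theommp} and the decomposition theorem \cite[Theorem A]{bgl}. A cover of $X$ is bimeromorphic to a product of a torus, of primitive symplectic varieties, and of Calabi--Yau varieties without holomorphic $2$-forms. The latter are projective, so they do not occur. Thus some cover of $X$ is fibered, or bimeromorphic to a torus, or bimeromorphic to a primitive symplectic variety.

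In the first case (a) holds. In the second case (b) holds: the torus contains no divisor, so its normal finite covers are \'etale. Suppose that no cover of $X$ is of the first two kinds, and choose $X_1$ of the third kind. Every cover $X_2$ of $X_1$ has in turn a cover of the third kind, so $h^{2,0}(X_2)\leq1$. The pull-back of the $2$-form of $X_1$ gives (c).
\end{proof}

\subsection{Spreading out}
A subset of an irreducible $\cC$-variety is \emph{thick} if it is not contained in a countable union of proper closed subvarieties. Nonempty Euclidean open sets are thick, and so are preimages of thick sets under dominant morphisms. If a countable union is thick, so is one of its members. In this subsection $f:X\to Y$ is a family and $\Sigma\subset Y$ is a thick set of regular values. After a base change, data indexed by $\Sigma$ are pulled back to the new base.

\begin{lemm}\label{lespread} Let $M$ be a compact $\cC$-variety and let $Z_y\subset X_y\times M$, $y\in\Sigma$, be closed analytic subspaces. After a base change, there is a closed subspace $Z\subset X\times M$ whose fiber is $Z_y$ for $y$ in a thick set. If the $Z_y$ are graphs of meromorphic maps $\phi_y$, there is a meromorphic map $\phi:X\dashrightarrow M$ restricting to $\phi_y$ for $y$ in a thick set.
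\end{lemm}
\begin{proof} Let $D$ be the Douady space of $X\times M$. By countability, some irreducible compact subvariety $Y'\subset Y\times D$ contains the points $(y,[Z_y])$ for a thick set of $y$. Choose $Y'$ of minimal dimension. It surjects onto $Y$, and by minimality these points are thick in $Y'$. We base change to a desingularization of $Y'$ and let $Z$ be the pull-back of the universal subspace.

Suppose $Z_y$ is a graph. By flatness and properness, $Z\to X$ is an isomorphism over a neighborhood of a general point of $X_y$. So $Z$ has exactly one component dominating $X$, and this component is the graph of $\phi$.
\end{proof}

\begin{rema}\label{remfibered}{\rm If the $X_y$, $y\in\Sigma$, are fibered, then after a base change there is a map $\phi:X\dashrightarrow M$ whose rank $r$ on the general fiber satisfies $0<r<\dim X_y$. Indeed, we may replace the given map on $X_y$ by the meromorphic map which sends a general point to the fiber through it, seen as a point of the Douady space of $X$. For a thick set of $y$, these maps have the same rank and land in the same component $M$. Lemma \ref{lespread} then applies.}
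\end{rema}

\begin{lemm}\label{lecover} (i) Let $X'_y\to X_y$, $y\in\Sigma$, be covers. After a base change, there is a cover $X''\to X$, with connected fibers over $Y$, such that $X''_y\to X_y$ factors meromorphically through $X'_y$ for $y$ in a thick set.

(ii) Let $X_y\dashrightarrow S_y$, $y\in\Sigma$, be bimeromorphic maps to compact spaces. After a base change and a modification of $X$, they are holomorphic for $y$ in a thick set.
\end{lemm}
\begin{proof} (i) We may assume that the degree $m$ is independent of $y$. The cover $X'_y$ is finite \'etale over the complement of a proper analytic subset $D_y$. By Lemma \ref{lespread}, we may assume that the $D_y$ are fibers of some $D\subset X$. Put $U=X\setminus D$. Base change by $X\to Y$ and shrink $Y$. Then $U\to Y$ is a fiber bundle with connected fibers and with a section, so
$$\pi_1(U)=\pi_1(U_y)\rtimes\pi_1(Y).$$
As $\pi_1(U_y)$ is finitely generated, the intersection $N$ of its subgroups of index $m$ is characteristic and of finite index. The subgroup $N\rtimes\pi_1(Y)$ defines a finite \'etale cover of $U$. Its fiber over $y$ is connected and dominates every connected \'etale cover of $U_y$ of degree $m$. We take for $X''$ a K\"ahler compactification mapping to $X$.

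(ii) By Hironaka's Chow lemma \cite{hironaka}, the map becomes holomorphic on the blow-up of a nonzero ideal $J_y\subset\cO_{X_y}$. By Lemma \ref{lespread}, we may assume that the $J_y$ are induced by an ideal $J\subset\cO_X$. Take a modification on which $J$ becomes invertible. Outside a proper subvariety of $Y$, its fibers are smooth modifications of $X_y$ on which $J_y$ is invertible.
\end{proof}

\subsection{Families with symplectic fibers}
For hyper-K\"ahler fibers the next statement is due to Campana \cite{campana06}. The case where the fibers are only bimeromorphically symplectic is raised in \cite{campana26}.

\begin{prop}\label{proiso} Let $f:X\to Y$ be a family. Assume that, for $y$ in a thick set, $a(X_y)=0$ and $H^{2,0}(X_y)$ is spanned by a generically nondegenerate form. Then, after a base change, $X$ is bimeromorphic over $Y$ to a product $Y\times F$.
\end{prop}
\begin{proof} These fibers, of dimension $2n$ say, have a nonzero canonical form, so they are not uniruled. By Theorem \ref{theommp} and Lemma \ref{lecover}(ii), we may assume that one of them, $X_0$, has a bimeromorphic morphism $\pi_0:X_0\to S_0$, where $S_0$ has canonical singularities and torsion canonical bundle.

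The image of $H^2(X)\to H^2(X_0)$ is a Hodge substructure whose real span contains a K\"ahler class. It is not of type $(1,1)$, since $X_0$ is not projective. Hence the $2$-form of $X_0$ is the restriction of a holomorphic $2$-form $\sigma$ on $X$. The form $\sigma^n$ gives a nonzero section of the torsion sheaf class $\omega_{S_0}$, so it trivializes $\omega_{S_0}$. As $S_0$ has rational singularities, it is Gorenstein.

We have $\pi_{0*}\cO=\cO$ and $R^1\pi_{0*}\cO=0$, so deformations of $X_0$ blow down to deformations of $S_0$ \cite[Proposition 11.4]{km}. Over a small polydisc $0\in\Delta\subset Y$, we get a proper flat map $\cS\to\Delta$ with central fiber $S_0$ and a morphism $\pi:f^{-1}(\Delta)\to\cS$ over $\Delta$ extending $\pi_0$. For $\Delta$ small, the fibers $S_t$ are normal, connected and Gorenstein, and $\cS$ is normal. The map $\pi$ is an isomorphism over a neighborhood of a general point of $S_0$. So $\pi$ is bimeromorphic, and so are the maps $X_t\to S_t$.

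Let $\cS^0$ be the locus where $\cS\to\Delta$ is smooth. Its complement has codimension $\geq2$. By the Hartogs theorem, $\sigma$ descends to $\cS^0$ and $\sigma^n$ defines a section of the line bundle $\omega_{\cS/\Delta}$ on $\cS$. This section has no zero on $S_0$, hence no zero at all if $\Delta$ is small. Thus $\sigma$ is nondegenerate on the fibers of $\cS^0\to\Delta$.

Each coordinate vector field of $\Delta$ therefore has a unique lift to $\cS^0$ which is $\sigma$-orthogonal to the fibers. By normality these lifts extend to $\cS$, and by properness their flows give isomorphisms $S_t\cong S_0$ for $t$ small. So $X_t$ is bimeromorphic to $X_0$ for $t$ in an open set. We conclude by Lemma \ref{lespread} with $M=X_0$.
\end{proof}

\section{Proof of Theorem \ref{theols}\label{secls}}
\subsection{Geometric sheaves}
Let $A$ be a quasi-projective variety. We denote by $\cG(A)$ the smallest class of constructible $\Q$-sheaves which is stable under subquotients and extensions and contains $R^ig_!\Q$ for all morphisms $g:Z\to A$ of quasi-projective varieties. It has the following properties.

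(G1) It is stable under pull-backs and tensor products, by base change and the K\"unneth formula.

(G2) If $A$ is irreducible and $G\in\cG(A)$, then after shrinking $A$, the sheaf $G$ is a local system whose constituents are direct summands of sheaves $R^ig_*\Q$ with $g$ smooth projective. This follows from resolution of singularities, excision, induction on the fiber dimension, and semisimplicity.

(G3) It is stable under $R^jh_!$. Indeed, by (G2) and d\'evissage it suffices to treat a summand $G$ of $R^ig_*\Q$, with $g$ smooth projective. Then $G[-i]$ is a summand of $Rg_*\Q$ by \cite{delignelef}, so $R^jh_!G$ is a summand of $R^{i+j}(hg)_!\Q$.

\smallskip
For local systems $L$ and $L'$, we write $L\prec L'$ if every constituent of $L$ is a constituent of $L'$. This relation is preserved by pull-back.

\begin{Defi} Let $F$ be a constructible sheaf on a $\cC$-variety $X$ and $Z\subset X$ an irreducible subvariety. We say that $F$ is geometric at $Z$ if there exist a smooth irreducible $\cC$-variety $Z'$, a dominant morphism $p:Z'\to Z$, a morphism $\mu:Z'\to A$ to a quasi-projective variety, and $G\in\cG(A)$, such that $p^*F$ and $\mu^*G$ are local systems and $p^*F\prec\mu^*G$. We say that $F$ is geometric if it is geometric at every $Z$.
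\end{Defi}
Taking dominant components of fibered products, one sees that geometric sheaves are stable under subquotients, extensions, tensor products and pull-backs. By definition, the property of being geometric at $Z$ can be checked after any dominant base change of $Z$.

\begin{lemm}\label{ledescent} Let $X$ be irreducible and let $F$ be geometric at $X$. After shrinking $X$, there exist a connected finite \'etale cover $p:X'\to X$ and a dominant morphism $\mu:X'\to A$ to a quasi-projective variety such that $p^*F$ is a local system whose constituents are of the form $\mu^*G$ with $G\in\cG(A)$.
\end{lemm}
\begin{proof} Start from $(Z',p,\mu,G)$ as in the definition. Let $W$ be the closure of the image of $(p,\mu):Z'\to X\times A$. After shrinking, $F$ and $G$ pull back to local systems on $W$, and we have a factorization $Z'\to W'\to W$ as in (\ref{eqstein}). Since $\pi_1(Z')\to\pi_1(W')$ is surjective, the relation $\prec$ already holds on $W'$.

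Embed $A$ in $\PP^N$ and take a general point $w\in W'$. The map $W'\to X$ is a submersion at $w$, with fiber of dimension $e$ say, and this fiber is immersed in $\PP^N$. Choose a linear subspace of codimension $e$ through the image of $w$ and transverse to the fiber. The component through $w$ of its preimage in $W'$ is \'etale over $X$ at $w$. Replacing $Z'$ by this component and shrinking, we may assume that $p$ is finite \'etale.

Finally, replace $A$ by the closure of the image of $\mu$ and apply (\ref{eqstein}) to $\mu$. As finite \'etale covers of quasi-projective varieties are quasi-projective, we may assume that $\mu$ is surjective on fundamental groups and that $G$ is a local system. The constituents of $\mu^*G$ are then the pull-backs of those of $G$.
\end{proof}

\subsection{Stability under direct images}
\begin{theo}\label{theostab} Let $f:X\to Y$ be a morphism of $\cC$-varieties and $F$ a geometric sheaf on $X$. Then the sheaves $R^if_!F$ are geometric.
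\end{theo}
Let us first deduce Theorem \ref{theols}.
\begin{proof}[Proof of Theorem \ref{theols}] By Theorem \ref{theostab}, $F=R^kf_*\Q$ is geometric. Apply Lemma \ref{ledescent} to get $p:B'\to B^0$. Here $B'$ is quasi-projective and $\mu$ is algebraic, since it is meromorphic on a projective compactification. So $p^*F\in\cG(B')$, and by (G3) the subsheaf $F\subset p_*p^*F$ lies in $\cG(B^0)$. We conclude by (G2) and Lemma \ref{lepol}, taking for $Y^0$ a disjoint union of the families which occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theostab}] We argue by induction on the maximal dimension $d$ of the fibers. As $R^if_!$ commutes with base change, we may assume that $Y$ is irreducible and prove only that $R^if_!F$ is geometric at $Y$. For this we may replace $Y$ by any irreducible $\cC$-variety dominating it. If $d=0$, such a base change makes $X$ a disjoint union of copies of $Y$, and the result is clear. Assume $d\geq1$. We have three reductions at our disposal.

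(R1) Let $Z\subset X$ be closed, with general fiber of dimension $<d$. By excision and induction, the assertions for $X$ and for $X\setminus Z$ are equivalent.

(R2) It suffices to prove the assertion on a finite \'etale cover $p:X'\to X$, because $F$ is a summand of $p_*p^*F$.

(R3) Suppose that $X$ is irreducible and has a meromorphic map to a compact $\cC$-variety $M$ of rank $r$ on the general fiber, with $0<r<d$. Then the assertion holds. Indeed, after shrinking, $f$ factors through a subvariety of $Y\times M$ as the composite of two morphisms with fibers of dimensions $d-r$ and $r$. We apply the induction hypothesis twice and use the Leray spectral sequence.

By (R1), (R2), Lemma \ref{ledescent} and d\'evissage, we may assume that $F=\mu^*G$, where $\mu:X\to A$ and $G\in\cG(A)$. Extending $G$ by zero, we take $A$ projective. After a base change and (R1), we may also assume that $X$ is smooth and irreducible with irreducible general fiber of dimension $d$. Changing notation, we now have a family $f:X\to Y$, a map $\mu:X\dashrightarrow A$, and the sheaf $\mu^*G$ on a Zariski open set of $X$.

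\smallskip
\emph{Case 1: $d=1$.} Every smooth compact curve embeds in $\PP^3$. By Lemma \ref{lespread}, after a base change there is a map $\phi:X\dashrightarrow\PP^3$ which is generically injective on the general fiber. Then $(f,\mu,\phi)$ maps $X$ bimeromorphically onto a subvariety $\Gamma\subset Y\times A\times\PP^3$. After shrinking $Y$, the subvariety $\Gamma$ is flat over $Y$. It is then the pull-back of the universal curve $h:Z\to H$ over a component $H$ of the Hilbert scheme of $A\times\PP^3$. The classifying map $Y\to H$ is a morphism of $\cC$-varieties by flattening \cite{hironaka}. By (R1), we may replace $X$ by $\Gamma$ and $F$ by the pull-back of $G$. The direct images are then pulled back from the sheaves $R^ih_!({\rm pr}_A^*G)$, which lie in $\cG(H)$ by (G3).

\smallskip
\emph{Case 2: $d\geq2$ and $a(X_y)>0$ for $y$ in a thick set.} By Lemma \ref{lespread}, after a base change there is a map $X\dashrightarrow\PP^1$ which is nonconstant on the general fiber. We apply (R3).

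\smallskip
\emph{Case 3: $a(X_y)=0$ for $y$ in a thick set.} Then $\mu$ is constant on the general fiber, so it factors through $Y$. By the projection formula we may assume $F=\Q$. By Lemmas \ref{letri} and \ref{lecover}(i) and by (R2), we may assume that one of the following holds for all $y$ in a thick set:

(a) $X_y$ is fibered;

(b) $X_y$ is bimeromorphic to a torus;

(c) $a(X_y)=0$ and $H^{2,0}(X_y)$ is spanned by a generically nondegenerate form.

\noindent In case (a) we use Remark \ref{remfibered} and (R3). In case (c), Proposition \ref{proiso} and (R1) reduce us to a product family, whose direct images are constant.

In case (b), we first treat $R^1f_*\Q$. By Lemma \ref{lepol}, over the regular values this local system is the $R^1$ of a family of polarized abelian varieties. On a finite \'etale cover it is thus pulled back from the universal family over a fine moduli space of polarized abelian varieties with level structure. The classifying map is meromorphic at infinity by Borel's theorem \cite{borel}. So $R^1f_*\Q$ is geometric at $Y$.

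Let now $E\subset X$ be the support of the cokernel of $f^*f_*\Omega^1_{X/Y}\to\Omega^1_{X/Y}$. For $y$ in our thick set, the Albanese map $\alpha:X_y\to T$ is bimeromorphic and $E_y$ is its exceptional locus. So $X_y\setminus E_y$ is identified with an open set of $T$, and the map $H^k_c(X_y\setminus E_y)\to H^k(X_y)$ factors through $\alpha^*$. After shrinking $Y$, all the sheaves involved are local systems, and we conclude that
$${\rm Ker}\,\big(R^kf_*\Q\to R^k(f_{\mid E})_*\Q\big)\subset{\rm Im}\,\big(\textstyle\bigwedge^kR^1f_*\Q\to R^kf_*\Q\big).$$
The general fiber of $E\to Y$ has dimension $<d$, so $R^k(f_{\mid E})_*\Q$ is geometric at $Y$ by induction. The same then holds for $R^kf_*\Q$.
\end{proof}

\section{Proof of Theorem \ref{theomain}\label{sechs}}
Let $\cK_0$ be the Tannakian category of Hodge structures generated by the cohomology of smooth projective varieties and the $H^1$ of simple complex tori. Its generators are semisimple, so $\cK_0$ is semisimple. By the K\"unneth formula and Poincar\'e duality, each irreducible object is a Tate twist of a summand of some $H^m(Y\times T)$, with $Y$ smooth projective and $T$ a product of simple tori. Multiplying $Y$ by projective spaces and taking products, we see that the same holds for each object of pure weight.

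Let $\cK$ be the class of mixed Hodge structures whose constituents lie in $\cK_0$. It is stable under subquotients, extensions, tensor products and duals. It contains the cohomology of all complex tori and of all smooth quasi-projective varieties. Theorem \ref{theomain} says that $H^*(X)\in\cK$.

\subsection{Symplectic varieties}
We need the Kuga--Satake construction of \cite{ksv} for symplectic varieties with arbitrary singularities. As in Tighe's treatment of isolated singularities \cite{tighe}, we deduce it from a hard Lefschetz theorem for the symplectic form. Symmetries of the complexes $I^p$ below are studied in \cite{tighesym}. The relevance of a coherent perversity condition was observed by Xin \cite{xin}, who treats varieties with a symplectic resolution.

Let $S$ be a normal complex space of dimension $2n$, embedded in a manifold $P$. Assume that $U=S_{\rm reg}$ carries a symplectic form $\sigma$ which extends to a resolution. By normality, $\cO_S$ has a Poisson bracket. We call $S$ \emph{admissible} if, for each $r$, the locus where the bracket has rank $\leq2r$ has dimension $\leq2r$. Algebraic symplectic varieties are admissible, because they have finitely many symplectic leaves \cite[Theorems 2.3 and 2.5]{kaledin}.

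Let ${\rm IC}_S$ be the intersection Hodge module and put
$$I^p={\rm gr}^F_{-p}{\rm DR}({\rm IC}_S)[p-2n]\in D^b_{\rm coh}(\cO_P).$$
The following facts are part of Saito's theory \cite{saito}; see also \cite[Sections 4 and 8]{ks}.

(I1) Let $\pi:X\to S$ be a projective resolution which is an isomorphism over $U$. Then $I^p$ is a direct summand of $R\pi_*\Omega^p_X$ and equals $\Omega^p_U$ on $U$.

(I2) $\cH^q(I^p)=0$ unless $p,q\geq0$ and $p+q\leq2n$.

(I3) $\mathbb D(I^p)\cong I^{2n-p}$, where $\mathbb D=R\cH om(-,\omega_P)[\dim P-2n]$.

(I4) For $x\in S$, there is a spectral sequence with $E_1^{p,q}=\cH^q(I^p)_x$ converging to the stalk $\cH^{p+q-2n}({\rm IC}_S)_x$ of the underlying perverse sheaf. If $n>0$, the abutment vanishes for $p+q=2n$.

(I5) The sheaves $\cH^q(I^p)$ do not depend on the embedding. If $S=\C^2\times S'$, then $I^p$ is a direct sum of pull-backs of the complexes $I^j$ of $S'$.

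By (I1), wedge product with $\sigma^k$ on $X$ induces a morphism
$$\phi_k:I^{n-k}\to R\pi_*\Omega_X^{n-k}\to R\pi_*\Omega_X^{n+k}\to I^{n+k},$$
which is an isomorphism over $U$.

\begin{lemm}\label{lelocal} If $S$ is admissible, then

(i) for $q\geq1$, the support of $\cH^q(I^p)$ has codimension $\geq2q+2$ in $S$;

(ii) the morphisms $\phi_k$ are isomorphisms.
\end{lemm}
\begin{proof} We first show that (i) implies (ii). Suppose that the cone $K$ of $\phi_k$ has a nonzero stalk at some point $x$. Localize at a minimal prime of its support in $\cO_{P,x}$. This prime has some codimension $c\geq2$ in $S$. By (i), all the localized $I^p$ have cohomology in degrees $\leq c/2-1$. So $K$ has cohomology in degrees $\leq c/2-1$, and by (I3), $\mathbb DK$ has cohomology in degrees $\leq c/2$. But $K$ now has cohomology of finite length, so $H^i(K)$ is Matlis dual to $H^{c-i}(\mathbb DK)$. Hence $K$ has cohomology in degrees $\geq c/2$, a contradiction.

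We prove (i) by induction on $n$, the case $n=0$ being trivial. Suppose that $\{u,v\}(x)\neq0$ for some functions $u,v$. Straightening the Hamiltonian field of $u$, we can choose $v$ with $\{u,v\}=1$. The two Hamiltonian flows commute and give Weinstein's splitting $S\cong\C^2\times S'$ near $x$, with $S'$ admissible. So (i) holds near $x$, by (I5) and induction.

The remaining points are isolated, by admissibility. Let $x$ be one of them. It suffices to show that $\cH^q(I^p)_x=0$ for $q\geq n$. Let $k\geq1$. By what precedes, the cone $K$ of $\phi_k$ is supported at $x$ in a neighborhood of $x$. We take stalks at $x$ and denote by $\mathfrak m$ the maximal ideal. For $q>n-k$ we have $H^q(I^{n+k})=0$ by (I2), so
$$H^{q-1}(K)\to H^q(I^{n-k})$$
is surjective. Since $K$ is supported at $\mathfrak m$, this map factors through $H^q_{\mathfrak m}(I^{n-k})$. By local duality and (I3), the latter group is Matlis dual to $H^{2n-q}(I^{n+k})$, which vanishes for $q<n+k$. Therefore $\cH^q(I^p)_x=0$ whenever $q\geq n$ and $p+q<2n$.

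Finally let $q\geq n$ and $p+q=2n$. In (I4), the differentials arriving at $(p,q)$ come from the groups $E^{p-r,q+r-1}$, which we have just shown to be zero. Those leaving $(p,q)$ vanish by (I2). So $E_1^{p,q}=E_\infty^{p,q}=0$.
\end{proof}

\begin{prop}\label{prosymp} Let $S$ be a primitive symplectic variety, $\pi:X\to S$ its functorial resolution and $U=S_{\rm reg}$. Then $W^k={\rm Im}\,(H^k(X)\to H^k(U))$ belongs to $\cK$.
\end{prop}
\begin{proof} We use the following results of Bakker and Lehn \cite[Sections 4--6]{bl}. The space $V=H^2(S)$ is pure, has dimension $\geq3$, and carries a nondegenerate rational symmetric form $\langle\,,\rangle$. The universal locally trivial deformation $(S_t)_{t\in\Delta}$ of $S=S_0$ has a smooth base and a simultaneous resolution $(X_t)$. The period map $t\mapsto[\sigma_t]$ is a local isomorphism onto the open set $\langle\sigma,\bar\sigma\rangle>0$ of the quadric $\langle\sigma,\sigma\rangle=0$. The set $\Delta^{\rm alg}$ of $t$ with $S_t$ projective is dense.

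We normalize so that $\langle\sigma_t,\bar\sigma_t\rangle=1$. The family of maps $X_t\to S_t\supset U_t$ is topologically trivial. So $V$, $W^k$ and the intersection cohomology $IH=IH^*(S_t)$ do not depend on $t$. For $u\in V_\C$, let $L_u$ be cup-product with $u$ on $IH_\C$. Let $\theta$ act on $IH^k$ by $k-2n$, where $2n=\dim S$.

Let $t\in\Delta^{\rm alg}$ and $\sigma=\sigma_t$. The decomposition theorem makes $IH$ a summand of $H^*(X_t)$, both as a Hodge structure and as an $H^*(S_t)$-module, and $IH^{p,q}=H^q(S_t,I^p)$. On these groups $\phi_k$ induces $L_\sigma^k$. By Lemma \ref{lelocal}, we get an $\mathfrak{sl}_2$-triple $(L_\sigma,p-n,\Lambda_\sigma)$, and by conjugation a triple $(L_{\bar\sigma},q-n,\Lambda_{\bar\sigma})$. An operator commuting with the first two members of a triple commutes with the third, so the two triples commute.

We now follow the method of \cite{verbitsky}, \cite{LL}, \cite{tighe}. For $u$ in the Zariski open set where $(L_u,\theta)$ extends to a triple $(L_u,\theta,\Lambda_u)$, put $M_u=\frac12\langle u,u\rangle\Lambda_u$. This is a rational function of $u$, defined over $\Q$. For $u=x\sigma+y\bar\sigma$ with $xy\neq0$, we have $\Lambda_u=x^{-1}\Lambda_\sigma+y^{-1}\Lambda_{\bar\sigma}$, hence
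$$M_u=y\Lambda_\sigma+x\Lambda_{\bar\sigma}.$$
So $M_{u+v}=M_u+M_v$ and $[M_u,M_v]=0$ for general $u,v$ in the plane spanned by $\sigma$ and $\bar\sigma$. As $t$ runs through $\Delta^{\rm alg}$, these planes are dense in an open set of the real Grassmannian, hence Zariski dense. The two identities therefore hold identically, and $M$ is linear.

From $[L_u,M_u]=\frac12\langle u,u\rangle\theta$, we see that
$$R_{u,v}=[L_u,M_v]-\tfrac12\langle u,v\rangle\theta$$
is alternating in $u,v$. Identify $\bigwedge^2V$ with $\so(V)$ by $(u\wedge v)w=\langle v,w\rangle u-\langle u,w\rangle v$. The tensor $\tau(u,v,w)=[[L_u,M_v],L_w]$ is symmetric in $u,w$ and satisfies
$$\tau(u,v,w)+\tau(v,u,w)=2\langle u,v\rangle L_w.$$
A tensor which is symmetric in $u,w$ and alternating in $u,v$ is zero, so these conditions determine $\tau$:
$$\tau(u,v,w)=\langle u,v\rangle L_w+\langle v,w\rangle L_u-\langle u,w\rangle L_v.$$
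Thus $[R_{u,v},L_w]=L_{(u\wedge v)w}$. The same argument gives $[R_{u,v},M_w]=M_{(u\wedge v)w}$. It follows that $\rho(u\wedge v)=R_{u,v}$ is a representation of $\so(V)$ on each $IH^k$, defined over $\Q$. For $t\in\Delta^{\rm alg}$ we have
\begin{equation}\label{eqweil} 2\rho(\sigma_t\wedge\bar\sigma_t)=2[L_{\sigma_t},\Lambda_{\sigma_t}]-\theta=p-q\quad\text{on }IH^{p,q}(S_t).\end{equation}

For these $t$, the space $W^k$ is a quotient Hodge structure of $IH^k$, since the other summands in the decomposition theorem are supported outside $U_t$. By (\ref{eqweil}), the kernel of $IH^k\to W^k$ is stable under the elements $\sigma_t\wedge\bar\sigma_t$, and these span $\so(V_\C)$. So $\rho$ descends to $W^k$. The Hodge structure of $W^k$, as a quotient of $H^k(X_t)$, varies continuously with $t$. Hence (\ref{eqweil}) holds on $W^k$ for all $t\in\Delta$, in particular for $t=0$.

Let $\so(V)$ act by left multiplication on the Clifford algebra $C(V)$. The purely imaginary element $2\sigma_0\wedge\bar\sigma_0$ has eigenvalues $\pm1$, so it makes $C(V)$ the $H^1$ of a complex torus, the Kuga--Satake torus. Since $C(V)$ is a faithful representation of the simply connected group ${\rm Spin}(V)$, the representation $W^k$ embeds in a sum of tensor products of $C(V)$ and its dual. By (\ref{eqweil}), the embedding commutes with the operators $p-q$. So it is a morphism of Hodge structures after Tate twists, and $W^k\in\cK$.
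\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem \ref{theomain}] We show that $H^*(X)\in\cK$ by induction on $n=\dim X$, the case $n\leq1$ being clear. By resolution and excision, the induction hypothesis gives $H^*_c(Z)\in\cK$ for all $\cC$-varieties $Z$ of dimension $<n$. By duality, $H^*(Z)\in\cK$ if $Z$ is also smooth. So for $U\subset X$ dense and Zariski open, the kernel and cokernel of $H^*(X)\to H^*(U)$ lie in $\cK$. In particular the assertion is bimeromorphically invariant. It also suffices to prove it for a cover of $X$, since pull-back to a cover is injective.

\smallskip
\emph{Case 1: $a(X)>0$.} We may assume that there is a family $f:X\to C$ over a curve. Choose an affine open set $C^0$ over which $f$ is smooth, and $g:Y^0\to C^0$ as in Theorem \ref{theols}. Put $U=f^{-1}(C^0)$ and fix $c\in C^0$. As $C^0$ has the homotopy type of a graph, the Leray spectral sequences give
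\begin{align*}
N^k(U)&:={\rm Ker}\,(H^k(U)\to H^k(X_c))=H^1(C^0,R^{k-1}f_*\Q),\\
N^{j+1}(Y^0)&:={\rm Ker}\,(H^{j+1}(Y^0)\to H^{j+1}(Y_c))=H^1(C^0,R^jg_*\Q).
\end{align*}
These are mixed Hodge substructures. Since $H^k(X_c)\in\cK$, it suffices to prove that $N^k(U)\in\cK$. Let $M_j={\rm Hom}(R^jg_*\Q,R^{k-1}f_*\Q)$ be the space of morphisms of local systems. By Theorem \ref{theols}, $N^k(U)$ is spanned by the images of the evaluation maps
$${\rm ev}_j:M_j\otimes N^{j+1}(Y^0)\to N^k(U).$$
We will show that each image is a mixed Hodge substructure lying in $\cK$. For this we may assume that $Y^0$ is connected, of relative dimension $e$.

Let $Z^0=U\times_{C^0}Y^0$, with projections $p_1,p_2$, and let $Z\to C$ be a K\"ahler compactification. Put $l=2e-j+k-1$. By Poincar\'e duality, ${\rm Hom}(H^j(Y_c),H^{k-1}(X_c))(-e)$ is a K\"unneth component of $H^l(Z_c)$, and $M_j(-e)$ is its monodromy invariant part. By the invariant cycle theorem, $M_j(-e)$ is a Hodge substructure, and its preimage $\widetilde M\subset H^l(Z)$ surjects onto it. We have $M_j\in\cK$, because $Y_c$ is projective and $H^*(X_c)\in\cK$.

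Consider the morphism of mixed Hodge structures
\begin{equation}\label{eqev}\widetilde M\otimes N^{j+1}(Y^0)\to H^k(U)(-e),\qquad m\otimes v\mapsto p_{1*}(m_{\mid Z^0}\cup p_2^*v).\end{equation}
The correspondence $m$ defines a morphism $Rg_*\Q\to Rf_*\Q[k-1-j]$ in the derived category of $C^0$. On $R^jg_*\Q$ it induces the image of $m$ in $M_j$. By functoriality of the Leray spectral sequence, (\ref{eqev}) is, up to sign, the composite of ${\rm ev}_j$ with the surjection
$$\widetilde M\otimes N^{j+1}(Y^0)\to M_j(-e)\otimes N^{j+1}(Y^0).$$
So the image of ${\rm ev}_j$ is a quotient mixed Hodge structure of $M_j\otimes N^{j+1}(Y^0)$. It lies in $\cK$, as $Y^0$ is quasi-projective.

\smallskip
\emph{Case 2: $a(X)=0$.} We apply Lemma \ref{letri} and replace $X$ by a cover. If $X$ is bimeromorphic to a torus, there is nothing to prove. If it is bimeromorphic to a primitive symplectic variety, we use Proposition \ref{prosymp}.

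Otherwise we may assume that there is a family $f:X\to Y$ with $0<\dim Y<n$. Here $a(Y)=0$. The sheaves $R^kf_*\Q$ are geometric by Theorem \ref{theostab}. In Lemma \ref{ledescent} the variety $A$ must be a point, since covers of $Y$ have algebraic dimension zero. So after a generically finite base change, these local systems have trivial constituents. By Lemma \ref{lepol} they are then constant over a dense Zariski open set $Y^0$ of regular values.

Let $U=f^{-1}(Y^0)$. By the invariant cycle theorem, $H^*(U)\to H^*(X_y)$ is surjective. Let $J_p\subset H^*(U)$ be the ideal generated by $f^*H^{\geq p}(Y^0)$. It is a mixed Hodge substructure. By the Leray--Hirsch theorem, $H^*(U)/J_1\cong H^*(X_y)$, and cup-product gives surjective morphisms
$$H^p(Y^0)\otimes H^*(X_y)\to J_p/J_{p+1}.$$
Both factors lie in $\cK$ by induction. Hence $H^*(U)\in\cK$.
\end{proof}

\section{Polarizable Hodge structures and further remarks\label{secfurther}}
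\subsection{Proof of Theorem \ref{theopol} and Corollary \ref{coromt}}
We need the case of tori, for which see \cite{charles}. Here is a proof of the version we use, based on Deligne's construction \cite[2.3.10]{deligneshimura}.

\begin{lemm}\label{letori} Let $V=H^1(T)$ be semisimple and let $H\subset\bigwedge^jV$ be a polarizable Hodge substructure. Then $H$ lies in the Tannakian category generated by the cohomology of abelian varieties.
\end{lemm}
\begin{proof} The Hodge group $G$ of $V$ is reductive. Let $\g$ be its Lie algebra and $\eta\in\g_\C$ the operator $p-q$. Let $\g_1$ be the sum of the nonabelian $\Q$-simple ideals acting nontrivially on $H$, and $G_1\subset G$ the corresponding connected subgroup. Write $\g=\g_1\oplus\g_2$ as a sum of ideals, and $\eta=\eta_1+\eta_2$. Note that $\g_2$ acts on $H$ through a commutative algebra.

As $H$ is polarizable, conjugation by $\exp(\pi i\eta_1/2)$ is a Cartan involution of $G_{1,\R}$. This involution is inner, so the conjugate of a complex representation of $\g_1$ is isomorphic to its dual. The homomorphisms to $\C$ of the center $Z$ of ${\rm End}_{\g_1}(V)$ correspond to the isotypic components of $V_\C$. Complex conjugation acts on them as duality, hence commutes with ${\rm Aut}(\C)$. It follows that $E=Z\otimes\Q(i)$ is a product of CM fields.

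Let $V'=V\otimes\Q(i)$, and write $V'_\C=\bigoplus_\tau V'_\tau$, where $\tau$ runs through the homomorphisms $E\to\C$. Each $V'_\tau$ is a multiple of an irreducible $\g_1$-module occurring in $V_\C$. Now $\eta$ has eigenvalues $\pm1$ on $V_\C$ and $\eta_2$ commutes with $\g_1$. So the eigenvalues of $\eta_1$ on $V'_\tau$ lie in $\{c_\tau-1,c_\tau+1\}$ for some rational number $c_\tau$. Since $\bar\eta_1=-\eta_1$ and $\bar\tau\neq\tau$, we can choose these numbers with $c_{\bar\tau}=-c_\tau$.

Let $\eta_3\in E\otimes\C$ act by $-c_\tau$ on $V'_\tau$. Then $\eta_1+\eta_3$ defines a Hodge structure of weight one on $V'$. Its Hodge group is contained in $G_1\cdot U_E$, where $U_E=\{x\in E,\ x\bar x=1\}$. As $U_E(\R)$ is compact, the Weil operator induces a Cartan involution of this group. Hence $V'$ is polarizable, and is the $H^1$ of an abelian variety.

The group $G_1$ acts faithfully on $V'$. So $H$ is spanned by the images of finitely many evaluation maps $M\otimes N\to H$, where $N$ is a tensor product of copies of $V'$ and its dual and $M={\rm Hom}_{\g_1}(N,H)$. The space $M$ is a Hodge substructure of $N^\vee\otimes H$, so it is polarizable. Its operator $p-q$ is induced by $\eta_2$ and $\eta_3$, so its Hodge group is commutative. Such a Hodge structure comes, up to twist, from an abelian variety of CM type \cite{abdulali}. This proves the lemma.
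\end{proof}

\begin{proof}[Proof of Theorem \ref{theopol}] As $H$ is semisimple, we may assume that it is irreducible. We have shown that $H\in\cK_0$. So $H$ embeds in $H_1\otimes\bigwedge^jV$, where $H_1$ is a twist of the cohomology of a smooth projective variety and $V=H^1(T)$ is semisimple. The image $H_2$ of the induced map $H_1^\vee\otimes H\to\bigwedge^jV$ is polarizable, and $H\subset H_1\otimes H_2$. We apply Lemma \ref{letori} to $H_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coromt}] (i) The algebra $\g/\uu$ is the Lie algebra of the Hodge group of $H^*(X)^{ss}$. It is thus a quotient of the reductive Lie algebra attached to $H^*(Y)\oplus H^1(T)$, for some projective $Y$ and some product $T$ of simple tori. A simple ideal of the latter embeds, as a Hodge structure, in ${\rm End}\,H^*(Y)$ or in ${\rm End}\,H^1(T)$. The first is polarizable and the second has level at most two.

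(ii) Let $\omega$ be a K\"ahler class, and let $x\in\uu^{p,-p}$ satisfy $x\omega=0$. Since $x$ is a derivation of $H^*(X,\C)$ which kills the top degree, it preserves the Lefschetz decomposition and is skew for the polarization defined by $\omega$. Its adjoint for the Hodge metric is then $\pm\bar x$. But ${\rm tr}(x\bar x)=0$, because $\uu$ is the Lie algebra of a unipotent group. So $x=0$. The condition $x\omega=0$ is automatic if $|p|\geq2$, and also if $x$ acts trivially on $H^2(X,\C)$.
\end{proof}

\subsection{Further remarks\label{secremarks}}
\begin{rema}{\rm Let $V$ be a rational quadratic space of signature $(2p+1,m-1)$, with $p,m\geq2$. Give it a very general compatible Hodge structure with Hodge numbers $(p,m,p)$, the form being positive on $(V^{2,0}\oplus V^{0,2})_\R$. The algebra $\Q\oplus V\oplus\Q$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations for a real $(1,1)$-class. The Hodge group is ${\rm SO}(V)$. Its Lie algebra is not polarizable, since the form is indefinite on $V^{1,1}_\R$, and it has a component of type $(2,-2)$. By Corollary \ref{coromt}, no twist of $V$ is a subquotient of the cohomology of a compact K\"ahler manifold, in any degree or dimension.}
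\end{rema}

\begin{rema}\label{remss}{\rm Theorem \ref{theomain} is false without the semisimplification. Let $J\to\PP^1$ be a very general elliptic surface with a section and $p_g\geq2$. Let $H\subset H^2(J)$ be the orthogonal complement of the section and the fiber. Its Hodge group is ${\rm SO}(H)$, since the monodromy group is Zariski dense \cite{djf}. Let $X$ be a non-projective Tate--Shafarevich twist of $J$ \cite{kodaira}. It is K\"ahler, and its fiber class $e$ satisfies $e^\perp/\Q e\cong H$.

Every Hodge class on $X$ is orthogonal to $e$, as otherwise $X$ would be projective. So $H^2(X)$ is not semisimple and $\uu\neq0$. As $\uu$ acts trivially on the graded pieces of $\Q e\subset e^\perp\subset H^2(X)$, it embeds in $H(1)$. Hence $\uu\cong H(1)$.

Suppose that $H^2(X)$ is a twist of a subquotient of $H^*(Y\times T)$, with $Y$ projective and $T$ any torus. The unipotent radical of the Hodge group of $Y\times T$ acts trivially on $H^*(Y)$, so $\uu$ is a subquotient of ${\rm End}\,H^1(T)$. Then ${\rm SO}(H)$ is a quotient of the Hodge group of $T$, and $\so(H)$ has level at most two. This contradicts $p_g\geq2$.}
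\end{rema}

\begin{rema}{\rm In the situation of Theorem \ref{theols}, the argument of Case 1 in the proof of Theorem \ref{theomain} shows that ${\rm Hom}(R^jg_*\Q,R^kf_*\Q)$ is a constant Hodge structure in $\cK$. As a variation of Hodge structure, $R^kf_*\Q$ is a quotient of $\bigoplus_j{\rm Hom}(R^jg_*\Q,R^kf_*\Q)\otimes R^jg_*\Q$. Its irreducible subquotients thus occur, up to twist, in the product of a smooth projective family over $B^0$ with a \emph{fixed} complex torus.}
\end{rema}

Our methods leave the following questions open.
\begin{question} Which extensions of objects of $\cK_0$ occur in compact K\"ahler manifolds? Are they all generated by tori and by twists as in Remark \ref{remss}?
\end{question}
\begin{question} Can one take $r=0$ in Theorem \ref{theopol}?
\end{question}
\begin{question} Does Theorem \ref{theols} hold for a smooth proper K\"ahler family over a quasi-projective base whose total space has no K\"ahler compactification?
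\end{question}

\begin{thebibliography}{99}
\bibitem{abdulali} S. Abdulali. Hodge structures of CM-type, J. Ramanujan Math. Soc. 20 (2005).
\bibitem{bgl} B. Bakker, H. Guenancia, C. Lehn. Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties, Invent. Math. 228 (2022).
\bibitem{bl} B. Bakker, C. Lehn. The global moduli theory of symplectic varieties, J. Reine Angew. Math. 790 (2022).
\bibitem{borel} A. Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem, J. Differential Geom. 6 (1972).
\bibitem{campana06} F. Campana. Isotrivialit\'e de certaines familles k\"ahl\'eriennes de vari\'et\'es non projectives, Math. Z. 252 (2006).
\bibitem{campana26} F. Campana. Bogomolov decomposition and compact K\"ahler manifolds of algebraic dimension zero, arXiv:2605.19713.
\bibitem{charles} F. Charles. Two results on the Hodge structure of complex tori, arXiv:2106.11069.
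\bibitem{claudon} B. Claudon. Smooth families of tori and linear K\"ahler groups, Ann. Fac. Sci. Toulouse Math. 27 (2018).
\bibitem{djf} A. J. de Jong, R. Friedman. On the geometry of principal homogeneous spaces, Amer. J. Math. 133 (2011).
\bibitem{delignelef} P. Deligne. Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales, Publ. Math. IH\'ES 35 (1968).
\bibitem{delignehodge} P. Deligne. Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem{deligneshimura} P. Deligne. Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem{fujikidouady} A. Fujiki. Closedness of the Douady spaces of compact K\"ahler spaces, Publ. RIMS 14 (1978); Countability of the Douady space of a complex space, Japan. J. Math. 5 (1979); On the Douady space of a compact complex space in the category $\cC$, Nagoya Math. J. 85 (1982).
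\bibitem{fujikimhs} A. Fujiki. Duality of mixed Hodge structures of algebraic varieties, Publ. RIMS 16 (1980).
\bibitem{fujikistructure} A. Fujiki. On the structure of compact complex manifolds in $\cC$, Adv. Stud. Pure Math. 1 (1983).
\bibitem{hwmmp} C. Hacon, P. Wang. Termination of the K\"ahler MMP with scaling, arXiv:2611.29683.
\bibitem{hwapprox} C. Hacon, P. Wang. Algebraic approximation of minimal K\"ahler varieties, arXiv:2612.29544.
\bibitem{hironaka} H. Hironaka. Flattening theorem in complex-analytic geometry, Amer. J. Math. 97 (1975).
\bibitem{huliu} Z. Hu, K. Liu. Good minimal models and termination with scaling for compact K\"ahler pairs, arXiv:2611.41013.
\bibitem{jiangli} T. Jiang, J. Li. Projective realizations of K\"ahler groups, arXiv:2611.39577.
\bibitem{kaledin} D. Kaledin. Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem{ks} S. Kebekus, C. Schnell. Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities, J. Amer. Math. Soc. 34 (2021).
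\bibitem{kodaira} K. Kodaira. On compact analytic surfaces II, III, Ann. of Math. 77, 78 (1963).
\bibitem{km} J. Koll\'ar, S. Mori. Classification of three-dimensional flips, J. Amer. Math. Soc. 5 (1992).
\bibitem{ksv} N. Kurnosov, A. Soldatenkov, M. Verbitsky. Kuga--Satake construction and cohomology of hyperk\"ahler manifolds, Adv. Math. 351 (2019).
\bibitem{lin} H.-Y. Lin. Algebraic approximations of compact K\"ahler threefolds, arXiv:1710.01083.
\bibitem{LL} E. Looijenga, V. Lunts. A Lie algebra attached to a projective variety, Invent. Math. 129 (1997).
\bibitem{oai1} OpenAI. Log abundance in characteristic zero, preprint (2026), \url{github.com/openai/math}.
\bibitem{oai2} OpenAI. Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity, preprint (2026), \url{github.com/openai/math}.
\bibitem{ou} W. Ou. A characterization of uniruled compact K\"ahler manifolds, preprint (2025).
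\bibitem{pps} G. Pareschi, M. Popa, C. Schnell. Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds, Geom. Topol. 21 (2017).
\bibitem{saito} M. Saito. Modules de Hodge polarisables, Publ. RIMS 24 (1988); Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem{schmid} W. Schmid. Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).
\bibitem{simpson} C. Simpson. The Hodge filtration on nonabelian cohomology, Proc. Sympos. Pure Math. 62, Part 2 (1997).
\bibitem{tighe} B. Tighe. The LLV algebra for primitive symplectic varieties with isolated singularities, arXiv:2211.06776.
\bibitem{tighesym} B. Tighe. Symmetries and vanishing theorems for symplectic varieties, arXiv:2410.07515.
\bibitem{verbitsky} M. Verbitsky. Cohomology of compact hyperk\"ahler manifolds and its applications, Geom. Funct. Anal. 6 (1996).
\bibitem{verdier} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. 36 (1976).
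\bibitem{voisin} C. Voisin. On the homotopy types of compact K\"ahler and complex projective manifolds, Invent. Math. 157 (2004).
\bibitem{voisinjdg} C. Voisin. On the homotopy types of K\"ahler manifolds and the birational Kodaira problem, J. Differential Geom. 72 (2006).
\bibitem{voisinspec} C. Voisin. Compact K\"ahler manifolds with no projective specialization, arXiv:2101.01075.
\bibitem{xin} Z. Xin. Perverse-Hodge complexes for Lagrangian fibrations and symplectic resolutions, arXiv:2503.14890.
\end{thebibliography}
\end{document}
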